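\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bt}{\mathbf t}
\newcommand{\ov}{\overline}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Finite jet determination of CR mappings]{Finite jet determination of degenerate CR mappings into real-analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

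\begin{abstract}
We study real-analytic CR mappings from a minimal real-analytic generic submanifold $M$ into a real-analytic set $\hat M$, in any codimension and with no restriction on the degeneracy of the mapping. We show that the mappings which cannot be deformed holomorphically at generic points all belong to one subanalytic family, and are determined by their jets of a fixed order at any one point. In particular, finite jet determination holds for all mappings into $\hat M$ exactly when $\hat M$ contains no complex curve. Results of this generality were known only for semialgebraic targets. We also show that the germs of mappings into a compact real-analytic set form finitely many finite-dimensional analytic families. For strictly pseudoconvex targets, the dimensions of these families are bounded in terms of the dimensions of $M$ and $\hat M$ alone.
\end{abstract}

\maketitle

\section{Introduction}

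By the theory of E. Cartan, Tanaka, and Chern and Moser \cite{CM74}, a CR diffeomorphism between strictly pseudoconvex hypersurfaces is determined by its $2$-jet at a point. A basic question about CR submanifolds is how much of this finiteness survives for embeddings into a hypersurface of higher dimension. Much is known when the target is a sphere. Smooth CR mappings between spheres are rational of bounded degree \cite{For89}, embeddings of low codimension are rigid \cite{EHZ04}, and degenerate embeddings lie in plane sections of controlled dimension \cite{Ebe13}. These results rest on the projective structure of the sphere. In this paper, we shall consider targets that are only assumed to be real-analytic.

The difficulty in positive codimension is degeneracy. Let $f\colon M\to\hat M$ be a CR mapping between hypersurfaces, $\hat\rho$ a defining function for $\hat M$, and $L_1,\ldots,L_n$ a basis of the $(1,0)$-vector fields on $M$. Following Lamel \cite{Lam01}, and in the notation of \cite{Ebe13}, one forms the spaces
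\begin{equation}\label{Ej}
\hat E_j(p):=\operatorname{span}_{\bC}\{L^J(\hat\rho_{\bar Z}\circ f)(p)\colon |J|\le j\}.
\end{equation}
If these eventually fill the cotangent space of the target space, then the differentiated mapping equation can be solved for $f$, and the methods of the equidimensional theory apply (\cite{Zai97}, \cite{BER99}, \cite{Lam01}). In general they do not. Their dimensions may also jump from point to point, in a way that depends on $f$. Ebenfelt and Lamel \cite{EL04} obtained finite jet determination results for embeddings of constant degeneracy. Mir and Zaitsev \cite{MZ21} treated all mappings into spheres, Lamel and Mir \cite{LM22} a large class of mappings into Nash manifolds, and Lamel, Mir, and Rond \cite{LMR23} all mappings into Nash sets without complex curves. These three papers use the algebraicity of the target. To our knowledge, the problem has remained open for real-analytic targets, even strictly pseudoconvex ones. It cannot be reduced to the algebraic case by embedding the target, since most real-analytic hypersurfaces do not embed in algebraic ones \cite{For04}.

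To formulate our main result, we need some terminology. Throughout, $M\subset\bC^{n+c}$ is a real-analytic generic submanifold of CR dimension $n\ge1$ and codimension $c\ge1$, which is minimal (equivalently, of finite type) at each of its points. The target $\hat M$ is a real-analytic subset, possibly singular, of an open set in $\bC^{N+1}$. By a \emph{germ} $f\colon(M,p)\to\hat M$ we mean a germ at $p\in M$ of a holomorphic mapping sending $M$ into $\hat M$. This is the same as a germ of a real-analytic CR mapping. Its $k$-jet is denoted by $j^k_pf$.

A \emph{holomorphic deformation} of $f$ at a point $p'\in M$ (cf.\ \cite{Mir17}, \cite{LM18}) is a holomorphic mapping $F(z,\epsilon)$, defined near $(p',0)\in\bC^{n+c}\times\bC$ and not independent of $\epsilon$, such that
$$
F(z,0)=f(z),\qquad F(z,\epsilon)\in\hat M\ \text{ for } z\in M.
$$
We shall call the germ $f\colon(M,p)\to\hat M$ \emph{flexible} if it has a holomorphic deformation at every point of a dense open subset of some neighborhood of $p$ in $M$. Otherwise $f$ is \emph{inflexible}. A flexible germ is not determined by any jet at those points (Example \ref{exflex}). Our main result says that this is the only obstruction.

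\begin{Thm}\label{Main}
Let $K\subset M$ and $\hat K\subset\hat M$ be compact, and let $\cS$ be the set of all inflexible germs $f\colon(M,p)\to\hat M$ with $p\in K$ and $f(p)\in\hat K$.
\begin{itemize}
\item[(a)] There is an integer $k$ such that any two germs in $\cS$ at the same point $p$ with the same $k$-jet at $p$ are equal.
\item[(b)] There is a globally subanalytic set $\cF\subset\bR^a\times\bC^{n+c}\times\bC^{N+1}$, for some $a$, with the following property. Every germ in $\cS$ has a representative, on a ball centered at its base point, whose graph is the fiber $\cF_\lambda$ over some $\lambda\in\bR^a$.
\end{itemize}
\end{Thm}

Each single germ is of course subanalytic. The content of (b) is that finitely many parameters suffice for all of them, although there is no bound on their derivatives or radii of convergence. It takes the place of the degree bound for rational mappings between spheres.

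Inflexibility is automatic in the usual situations. Let $\cE$ be the set of points of $\hat M$ through which there passes a complex curve contained in $\hat M$.

\begin{Cor}\label{cor}
The following germs $f\colon (M,p)\to\hat M$ are inflexible, so that Theorem $\ref{Main}$ applies to them:
\begin{itemize}
\item[(i)] all germs that do not send a neighborhood of $p$ in $M$ into $\cE$;
\item[(ii)] all CR transversal germs, if $M$ and $\hat M$ are Levi nondegenerate hypersurfaces of the same signature;
\item[(iii)] all germs with $\det df\not\equiv0$, if $\hat M\subset\bC^{n+c}$ is a holomorphically nondegenerate generic submanifold of codimension $c$.
\end{itemize}
In particular, let $\Omega\subset\bC^{n+1}$ and $\hat\Omega\subset\bC^{N+1}$ be bounded domains with smooth real-analytic boundaries. Then there is an integer $k$ such that two proper holomorphic mappings $\Omega\to\hat\Omega$ are equal whenever they extend holomorphically near a point $p\in\partial\Omega$ and have the same $k$-jet at $p$.
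\end{Cor}

For Nash targets, finite determination in case (i) is the theorem of \cite{LMR23}, and case (ii) is treated in \cite{LM22}. In case (iii), each individual mapping was known to be finitely determined (\cite{BMR02}, \cite{Juh09}). Here one order serves for all mappings and all points of $K$.

Our second result describes the set of all mappings.

\begin{Thm}\label{Param}
Assume that $\hat M$ contains no complex curve. Let $p\in M$, let $\hat K\subset\hat M$ be compact and subanalytic, and let $k$ be as in Theorem $\ref{Main}$ with $K=\{p\}$. Then the set $\cJ$ of $k$-jets of germs $f\colon(M,p)\to\hat M$ with $f(p)\in\hat K$ is a finite disjoint union of connected real-analytic submanifolds $S$ of the jet space. For each $S$ there is a real-analytic mapping $\Phi_S$, defined near $S\times\{p\}$ in $S\times\bC^{n+c}$, such that
$$
f=\Phi_S(j^k_pf,\cdot)\quad\text{whenever } j^k_pf\in S.
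$$
If $\hat M$ is a strictly pseudoconvex hypersurface, then $\dim S$ is bounded by a constant depending only on $n$, $c$, and $N$.
\end{Thm}

The following examples show the role of the hypotheses.

\begin{Ex}\label{exflex}
Let $F$ be a holomorphic deformation of $f$ at $p'$, and let $h\not\equiv0$ be a holomorphic function vanishing to a sufficiently high order $m$ at $p'$. Then $F(z,h(z))$ sends $M$ into $\hat M$, differs from $f$, and has the same $(m-1)$-jet at $p'$. If $\hat M$ contains a complex curve $\gamma(\epsilon)$, this applies to the constant mapping $\gamma(0)$. Thus finite jet determination holds for all germs into $\hat M$ if and only if $\cE=\emptyset$. Minimality cannot be dropped either: for every convergent real power series $h$, the mapping $(x,y)\mapsto(e^{ih(y)},0)$ sends $\{\operatorname{Im}y=0\}\subset\bC^2$ into the unit sphere.
\end{Ex}

\begin{Ex}
Let $M=\bS^n$ be the unit sphere in $\bC^{n+1}$, let $\phi(z)=z_1^m$, and put
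$$
\hat M=\{(z,u)\in\bC^{n+1}\times\bC\colon |z|<2,\ |z|^2+|u|^2-\varepsilon^2|\phi(z)|^2=1\}.
$$
For small $\varepsilon>0$ this is a compact strictly convex hypersurface. The embeddings $z\mapsto(z,\pm\varepsilon\phi(z))$ have the same $(m-1)$-jet where $z_1=0$. Hence the order $k$, unlike the number of parameters, cannot be bounded in terms of the dimensions. Now take for $\phi$ a smooth extension of $\exp(-(1-z_1)^{-1/2})$ from the closed ball. We obtain a $C^\infty$ strictly convex target and two $C^\infty$ CR embeddings that agree to infinite order at a point.
\end{Ex}

We conclude the introduction with a remark on the method and its limits.

\begin{Rem}
The proof enlarges $f$ by a higher order version of the spaces \eqref{Ej}. The enlarged mapping satisfies a finite-valued reflection identity that does not depend on $f$. Several ingredients are borrowed. Intersections of Segre varieties were used to produce complex varieties in a real-analytic set by Diederich and Forn{\ae}ss \cite{DF78}, and to handle degenerate mappings by Forstneri\v c \cite{For89}. The device of enlarging a mapping by linear data attached to its degeneracy is in \cite{MZ21}, \cite{LM22}, and the iteration along Segre chains is that of \cite{Zai97}, \cite{BER99}. The new point is that algebraic degree bounds can be replaced throughout by the uniformity of orders of vanishing in subanalytic families.

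The order $k$ is not effective, and we consider only real-analytic mappings. When $\cE=\emptyset$, every formal mapping $(M,p)\to\hat M$ converges \cite{LM18}. In that case Theorem \ref{Main}(a) also holds for formal mappings, and the $k$-jet of a $C^\infty$ CR mapping determines its Taylor series.
\end{Rem}

\section{Preliminaries}

\subsection{Definable sets}
We shall call a subset of $\bR^m$ \emph{definable} if it is globally subanalytic, that is, subanalytic in the projective completion of $\bR^m$. A mapping is definable if its graph is. Semialgebraic sets are definable, and so is the restriction of a real-analytic function to a relatively compact product of balls in its domain. We shall use the following standard facts (\cite{vdD98}, \cite{DM96}).

A set described in terms of definable sets by Boolean operations and quantifiers over real variables is definable. This applies to closures, suprema, derivatives, sets of isolated points, and linear spans, also in the presence of parameters. A definable set has finitely many connected components, and hence finitely many isolated points. A definable surjection has a definable section.

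Finally, given finitely many definable sets and mappings, there is a finite decomposition of $\bR^m$ into definable \emph{cells}, such that each set is a union of cells and each mapping is real-analytic on the cells in its domain. A cell is a connected, locally closed real-analytic submanifold, which some coordinate projection maps diffeomorphically onto an open set. Under projection to the first $m'$ coordinates, the images of the cells form a cell decomposition of $\bR^{m'}$, and their fibers are cells.

By a \emph{finite correspondence} we mean a definable set $\Psi\subset\bR^a\times\bR^b$ whose fibers $\Psi(x)\subset\bR^b$ are finite, possibly empty. It is a finite disjoint union of graphs of definable real-analytic mappings over cells, any two of these cells being equal or disjoint. By composing with a coordinate projection, we can extend each of these mappings to a definable real-analytic mapping on an open set.

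The next result is our source of uniformity. It follows from Miller's theorem \cite[Section 5]{Mil94} that only finitely many leading exponents occur in a definable family of functions of one variable.

\begin{Thm}\label{Miller}
Let $\varphi\colon\bR^a\times(0,1)\to[0,\infty)$ be definable. There is an integer $l\ge1$ such that, for each $\lambda\in\bR^a$, either $\varphi(\lambda,r)=0$ for all small $r$, or $\varphi(\lambda,r)\ge r^l$ for all small $r$.
\end{Thm}

We shall apply this to suprema and infima over subsets of spheres of radius $r$. These are always understood to be taken in $[0,1]$, after truncating at $1$.

\begin{Lem}\label{branch}
Let $\Gamma$ be a finite correspondence from $\bR^e\times\bR^m$ to $\bR^b$. There is a definable set $\cF\subset\bR^a\times\bR^m\times\bR^b$ with the following property. Suppose that $f$ is continuous on an open ball $U\subset\bR^m$ and that, for some $\alpha\in\bR^e$, we have $f(z)\in\Gamma(\alpha,z)$ for a dense set of $z\in U$. Then the graph of $f$ is a fiber $\cF_\lambda$.
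\end{Lem}

\begin{proof}
Include the center and radius of $U$ in $\alpha$. Choose a cell decomposition adapted to the set $\{z\in U\}$ and to the part of $\Gamma$ lying over it. For fixed $\alpha$, this partitions $U$ into cells, and the open ones have dense union. Over an open cell $C$, the set $\Gamma(\alpha,\cdot)$ is a finite disjoint union of continuous graphs, each closed in $C\times\bR^b$. The graph of $f|_C$ lies in this union, by density. Being connected, it is one of the graphs. Hence the graph of $f$ is the closure, in $U\times\bR^b$, of the fiber over $\alpha$ of some union of cells of $\Gamma$. There are finitely many such unions. Taking the choice of union as one more parameter, we obtain $\cF$.
\end{proof}

\subsection{Segre chains}
Near a given point of $M$, after a unitary change of coordinates $z=(x,y)\in\bC^n\times\bC^c$, the manifold is given by $y=\Theta(x,\bar z)$. Here $\Theta$ is holomorphic and $\partial\Theta/\partial\bar y$ is invertible. We write $x(z)$ for the first component of $z$, and put
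$$
\sigma(t,z):=(t,\Theta(t,\bar z)),\qquad t\in\bC^n.
$$
Thus $t\mapsto\sigma(t,z)$ parametrizes the Segre variety $Q_z$. Let $D$ be a small ball about the given point, such that $\sigma$ is real-analytic near the closure of $x(D)\times D$. The complexification
$$
\cM:=\{(z,w)\in D\times D\colon w=\sigma(x(w),z)\}
$$
is symmetric in $z$ and $w$. It is a complex manifold with coordinates $(z,\bar t)$, where $t=x(w)$, and $(z,z)\in\cM$ exactly when $z\in M$.

Let $s:=2c+2$. For $w_0\in D$ and $\bt=(t_1,\ldots,t_s)$, define the chain
\begin{equation}\label{chain}
w_j:=\sigma(t_j,w_{j-1}),\qquad v(w_0,\bt):=w_s,
\end{equation}
as long as $t_j\in x(D)$ and $w_j\in D$. The mapping $v$ is definable. Since $\sigma$ is a submersion, so is each mapping $(w_0,\bt)\mapsto(w_j,w_{j-1})\in\cM$. We recall the following form of the minimality criterion of Baouendi, Ebenfelt, and Rothschild.

\begin{Lem}\label{Segre}
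Let $p\in M\cap D$. There are points $\bt^0$ arbitrarily close to $(x(p),\ldots,x(p))$ such that $v(p,\bt^0)=p$ and $v(p,\cdot)$ is a submersion at $\bt^0$.
\end{Lem}

\begin{proof}
Let $w_0=p$ and $e=c+1$. By \cite[Chapter X]{BER99}, minimality implies that $(t_1,\ldots,t_e)\mapsto w_e$ is a submersion at points arbitrarily close to $(x(p),\ldots,x(p))$. Take such a point and retrace the chain, by setting $t_{e+j}=x(w_{e-j})$. Then $w_s=p$. With $t_{e+1},\ldots,t_{s-1}$ fixed, the mapping $(w_e,t_s)\mapsto w_s$ is a submersion, because $x(w_s)=t_s$ and $\partial\Theta/\partial\bar y$ is invertible.
\end{proof}

\section{Finite determination of degenerate mappings}

We now turn to the proof of Theorem \ref{Main}. Each point of $\hat M$ lies in a ball $\hat D$ in which $\hat M$ is given by a single real equation $\hat\rho(\zeta,\bar\zeta)=0$ (take a sum of squares). We may assume that $\hat\rho(\zeta,\bar\eta)$ is holomorphic in $(\zeta,\bar\eta)$ near the closure of $\hat D\times\hat D$. Since $K$ and $\hat K$ are covered by finitely many balls $D$ and $\hat D$, it suffices to prove part (b) for germs with $p\in D$ and $f(p)\in\hat D$. We fix $D$, $\hat D$, and $\hat\rho$, and call an object \emph{universal} if it does not depend on $f$ or $p$.

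\subsection{Higher order degeneracy spaces}
Let $\cP_m$ be the space of polynomials of degree at most $m$ in $\xi\in\bC^{N+1}$. The \emph{$m$-th Taylor polynomial at $q$} of a holomorphic function $h$ will mean that of $\xi\mapsto h(q+\xi)$ at $0$, regarded as an element of $\cP_m$.

\begin{Lem}\label{span}
Let $U\subset\bC^{n+c}$ and $B\subset\bC^n$ be balls, and let $f\colon U\to\hat D$ be holomorphic. Let $g$ be a vector-valued function on $\hat D\times U\times B$, holomorphic in $(\zeta,z,\bar t)$, with $g(f(z),z,\bar t)\equiv0$.
\begin{itemize}
\item[(i)] For each $z\in U$ there are $t_1,\ldots,t_{N+1}\in B$ such that, near $f(z)$, the functions $g(\cdot,z,\bar t_j)$ have the same common zeros as all the functions $g(\cdot,z,\bar t)$, $t\in B$. The $t_j$ may be chosen outside any given proper analytic subset of $B$.
\item[(ii)] Let $W(z)\subset\cP_m$ be the span of the $m$-th Taylor polynomials at $f(z)$ of the components of $g(\cdot,z,\bar t)$, $t\in B$, and let $\kappa\ge\dim\cP_m$. For $(z,\bar t)$ outside a proper analytic subset, $W(z)$ is spanned by the $m$-th Taylor polynomials at $f(z)$ of the components of $\partial_{\bar t}^\alpha g(\cdot,z,\bar t)$, $|\alpha|\le\kappa$.
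\end{itemize}
\end{Lem}

\begin{proof}
(i) Let $X$ be the germ at $f(z)$ of the common zero set. If an irreducible germ $Y$ is not contained in $X$, then $g(\cdot,z,\bar t)$ vanishes on $Y$ only for $t$ in a proper analytic subset of $B$. We can therefore choose the $t_j$ successively so that, after $j$ steps, every component of the zero set which is not contained in $X$ has dimension at most $N+1-j$. Since $f(z)\in X$, no such component remains after $N+1$ steps.

(ii) The Taylor polynomials in question are holomorphic in $(z,\bar t)$. Let $r_j$ be the dimension of the span of those with $|\alpha|\le j$, over the field of meromorphic functions of $(z,\bar t)$. If $r_{j+1}=r_j$, then this span is closed under $\partial_{\bar t}$, and the sequence is constant from then on. Hence $r_j=r_\kappa$ for all $j\ge\kappa$. Outside a proper analytic subset, the polynomials with $|\alpha|\le\kappa$ have rank $r_\kappa$ at $(z,\bar t)$. They then span the same space as those of all orders, which is $W(z)$ by the identity theorem.
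\end{proof}

We next choose three universal integers $l$, $l'$, and $\kappa$. For parameters $q,\zeta,q_1,\ldots,q_{N+1}\in\hat D$, let
$$
X:=\{\eta\in\hat D\colon\hat\rho(\eta,\bar q_j)=0,\ j=1,\ldots,N+1\}.
$$
Apply Theorem \ref{Miller} to the supremum of $|\hat\rho(\eta,\bar\zeta)|$ over $\eta\in X$ with $|\eta-q|=r$. We obtain an integer $l$ such that, for all values of the parameters:

\medskip
\noindent{\bf (A)} \emph{If $\hat\rho(\eta,\bar\zeta)=O(|\eta-q|^{l+1})$ for $\eta\in X$ near $q$, then $\hat\rho(\cdot,\bar\zeta)$ vanishes on $X$ near $q$.}
\medskip

Let $\tau(q,\zeta)\in\cP_l$ be the $l$-th Taylor polynomial at $q$ of $\hat\rho(\cdot,\bar\zeta)$. It is holomorphic in $(q,\bar\zeta)$. Fix an ordered monomial basis of the exterior algebra $\bigwedge\cP_l$. For $q\in\hat D$ and $\omega\in\bigwedge\cP_l$, put
\begin{equation}\label{G}
G(\zeta;q,\omega):=\Big(\hat\rho(\zeta,\bar q),\ \ov{\omega\wedge\tau(q,\zeta)}\Big).
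\end{equation}
This function is definable, and holomorphic in $(\zeta,\bar q,\bar\omega)$. Apply Theorem \ref{Miller} to the infimum of $\sum_{j=1}^{N+1}|G(\zeta;a_j)|$ over $|\zeta-q|=r$, with parameters $q\in\hat D$ and $a_j\in\hat D\times\bigwedge\cP_l$. We obtain an integer $l'\ge l$ such that:

\medskip
\noindent{\bf (B)} \emph{If $q$ is an isolated common zero of $G(\cdot;a_1),\ldots,G(\cdot;a_{N+1})$, then $\sum_j|G(\zeta;a_j)|\ge|\zeta-q|^{l'}$ for $\zeta$ near $q$.}
\medskip

\noindent Finally, put $\kappa:=\dim\cP_{l'}$.

Now let $f\colon(M,p)\to\hat M$ be a germ with $p\in D$ and $f(p)\in\hat D$. Choose balls $U_0\ni p$ and $B_0\ni x(p)$ so small that $f$ is holomorphic, with values in $\hat D$, on an open subset of $D$ containing $U_0$ and $\sigma(B_0,U_0)$. Complexifying the mapping equation gives
\begin{equation}\label{basic}
\hat\rho\big(f(z),\ov{f(\sigma(t,z))}\big)=0,\qquad (z,t)\in U_0\times B_0.
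\end{equation}
Choose smaller balls $U\ni p$ and $B$ with $x(U)\subset B\subset B_0$ and $U\cup\sigma(B,U)\subset U_0$. Then
$$
\cU:=\{(z,\sigma(t,z))\colon z\in U,\ t\in B\}
$$
is an open neighborhood of $(p,p)$ in $\cM$. For $z\in U_0$, define the \emph{degeneracy space}
\begin{equation}\label{V}
V(z):=\operatorname{span}_{\bC}\{\tau(f(z),f(\sigma(t,z)))\colon t\in B_0\}\subset\cP_l.
\end{equation}
Replacing $B_0$ by $B$ gives the same space. For hypersurfaces, with $\hat\rho$ a defining function and $l=1$, it is the conjugate of $\bigcup_j\hat E_j(z)$ when $z\in M$.

For a subspace $V\subset\cP_l$, let $\omega(V)$ be the exterior product of a basis of $V$, normalized so that its first nonzero coordinate is $1$. We enlarge $f$ to the mapping
$$
H(z):=\big(f(z),\omega(V(z))\big).
$$
Let $d$ be the maximum of $\dim V(z)$ on $U_0$. The vectors in \eqref{V} are holomorphic in $z$. The exterior product of $d$ of them, for suitable fixed values of $t$, is a holomorphic mapping $\tilde\omega\not\equiv0$ on $U_0$. Let $\delta$ be its first coordinate that is not identically zero. Where $\delta\ne0$, we have $H=(f,\tilde\omega/\delta)$, so $H$ is holomorphic there. At such points $w$,
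\begin{equation}\label{meaning}
G(\zeta;H(w))=0\iff \hat\rho(\zeta,\ov{f(w)})=0\ \text{ and }\ \tau(f(w),\zeta)\in V(w).
\end{equation}

\subsection{A reflection identity}

\begin{Pro}\label{reflect}
There is a universal finite correspondence $\Psi$ such that, if $f$ is inflexible, then
\begin{equation}\label{refl}
H(z)\in\Psi(z,w,j^\kappa_wH)
\end{equation}
for all $(z,w)$ in a dense open subset of $\cU$.
\end{Pro}

\begin{proof}
With $w=\sigma(t,z)$, put
$$
g(\zeta,z,\bar t):=\ov{\delta(w)}\,G(\zeta;H(w)).
$$
By \eqref{G}, this extends across $\delta(w)=0$ to a holomorphic function of $(\zeta,z,\bar t)$ on $\hat D\times U\times B$. For $(z,w)\in\cU$ we have $z=\sigma(x(z),w)$, with $w\in U_0$ and $x(z)\in B_0$. Hence $\tau(f(w),f(z))\in V(w)$. Together with \eqref{basic} and \eqref{meaning}, this gives $g(f(z),z,\bar t)\equiv0$. Thus the graph $\gr f$ over $U$ is contained in the complex analytic set
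$$
\cC:=\{(z,\zeta)\in U\times\hat D\colon g(\zeta,z,\bar t)=0\text{ for all }t\in B\}.
$$
We denote the fibers of $\cC$ by $\cC_z$.

\medskip
\emph{Step 1: $\gr f$ is an irreducible component of $\cC$.} Suppose instead that it is strictly contained in a component $\cC'$. We shall show that $f$ is flexible.

Let $\pi\colon\tilde\cC\to\cC'$ be a resolution of singularities. Since $\pi$ is proper and surjective, some irreducible component of $\pi^{-1}(\gr f)$ maps onto $\gr f\cong U$. Resolving this component, we get a proper surjective holomorphic mapping from a manifold onto $U$. Its critical values form a proper analytic subset $A\subset U$. Near any $z_0\in U\setminus A$ there is, therefore, a holomorphic mapping $\beta$ into $\tilde\cC$ with $\pi(\beta(z))=(z,f(z))$.

The projection $\tilde\cC\to U$ has the section $\beta$, so it is a submersion at $\beta(z_0)$. Choose local coordinates $(z,u)$ on $\tilde\cC$ in which $\beta(z)=(z,0)$, and write $\pi(z,u)=(z,F(z,u))$. If $F$ were independent of $u$, then $\pi$ would send an open set, and hence all of $\tilde\cC$, into $\gr f$. This is not the case. Restricting $u$ to a suitable line, we obtain a holomorphic mapping $F(z,\epsilon)$, for $z$ near $z_0$ and $\epsilon$ in a disc, which is not independent of $\epsilon$ and satisfies
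$$
F(z,0)=f(z),\qquad F(z,\epsilon)\in\cC_z.
$$

Now let $z\in M$ be close to $z_0\in M\setminus A$, with $\delta(z)\ne0$, and put $q=f(z)$. Let
$$
X:=\{\eta\in\hat D\colon\hat\rho(\eta,\ov{f(\sigma(t,z))})=0\text{ for all }t\in B\}.
$$
Since $z=\sigma(x(z),z)$, the function $\delta(\sigma(\cdot,z))$ is not identically zero. By \eqref{meaning}, it follows that $\cC_z\subset X$, and that $\tau(q,\zeta)\in V(z)$ for every $\zeta\in\cC_z$. For such $\zeta$, the function $\hat\rho(\cdot,\bar\zeta)$ agrees to order $l$ at $q$ with a linear combination of functions vanishing on $X$. It is therefore $O(|\eta-q|^{l+1})$ on $X$. By Lemma \ref{span}(i), the set $X$ is defined near $q$ by $N+1$ of its equations. So (A) applies, and $\hat\rho(\cdot,\bar\zeta)$ vanishes on $X$ near $q$.

Taking $\zeta=F(z,\epsilon')$, we find that $\hat\rho(F(z,\epsilon),\ov{F(z,\epsilon')})=0$ for small $\epsilon$, and hence for all $\epsilon$ in the disc. In particular $F(z,\epsilon)\in\hat M$. Since $M$ is generic, proper complex analytic sets are nowhere dense in $M$, and the restriction $\delta(z)\ne0$ is removed by continuity. Thus $f$ has a holomorphic deformation at every point of $M\cap U\setminus A$. This contradicts the assumption that $f$ is inflexible.

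\medskip
\emph{Step 2: reduction to jets.} By Step 1, the point $f(z)$ is isolated in $\cC_z$ for $z$ outside a proper analytic subset of $U$. For $(z,w)\in\cU$ with $\delta(w)\ne0$, put
\begin{equation}\label{Z}
Z(z,w):=\Big\{\zeta\in\hat D\colon \partial_{\bar t}^\alpha\, G\big(\zeta;H(\sigma(t,z))\big)\Big|_{t=x(w)}=0,\ |\alpha|\le\kappa\Big\}.
\end{equation}
By the Leibniz rule, this is also the common zero set of the corresponding derivatives of $g$. It contains $f(z)$.

Take $(z,w)$ outside a proper analytic subset of $\cU$, so that the following hold:
\begin{itemize}
\item $\delta(z)\delta(w)\ne0$, and $q:=f(z)$ is isolated in $\cC_z$;
\item the conclusion of Lemma \ref{span}(ii) holds at $(z,\ov{x(w)})$ for $g$ with $m=l'$, and for $\hat\rho(\zeta,\ov{f(\sigma(t,z))})$ with $m=l$.
\end{itemize}
By Lemma \ref{span}(i), there are points $w_1,\ldots,w_{N+1}\in\sigma(B,z)$, with $\delta(w_j)\ne0$, such that $q$ is an isolated common zero of the $G(\cdot;H(w_j))$. By (B),
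$$
\sum_j|G(\zeta;H(w_j))|\ge|\zeta-q|^{l'}\quad\text{for $\zeta$ near $q$}.
$$
On the other hand, each component of $G(\cdot;H(w_j))$ agrees to order $l'$ at $q$ with a linear combination of the functions defining $Z(z,w)$. The sum on the left is therefore $O(|\zeta-q|^{l'+1})$ on $Z(z,w)$. We conclude that \emph{$f(z)$ is an isolated point of $Z(z,w)$}.

By the chain rule, the functions in \eqref{Z} are universal definable functions of $(\zeta,z,w,J)$, where $J=j^\kappa_wH$. Indeed, they are polynomials in the conjugated derivatives of $H$, with derivatives of $G$ and $\bar\sigma$ as coefficients. For an arbitrary jet $J$, define $\Psi(z,w,J)$ to be the set of pairs $(\zeta,\omega(V))$ obtained as follows. The point $\zeta$ is an isolated common zero of these functions. The space $V$ is the span of the $l$-th Taylor polynomials at $\zeta$ of their first components. Then $\Psi$ is a universal finite correspondence. For $J=j^\kappa_wH$ and $\zeta=f(z)$, the space $V$ equals $V(z)$, by our choice of $(z,w)$. This proves \eqref{refl}.
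\end{proof}

The jets of $H$ may lie entirely in the set where $\Psi$ is singular. Nevertheless, the identity \eqref{refl} can be differentiated.

\begin{Lem}\label{prolong}
For each $i\ge0$ there is a universal finite correspondence $\Psi_i$ with the following property. If \eqref{refl} holds on a dense open subset of $\cU$, then so does
$$
j^i_zH\in\Psi_i(z,w,j^{\kappa+i}_wH).
$$
\end{Lem}

\begin{proof}
Write $\Psi$ as a finite union of graphs over cells. Extend the corresponding mappings to definable real-analytic mappings $\psi_\nu$ on open sets. Consider the dense open set where \eqref{refl} holds and $\delta(z)\delta(w)\ne0$. It is covered by the preimages of these graphs under the continuous mapping $(z,w)\mapsto(z,w,j^\kappa_wH,H(z))$. The preimages are locally closed and finite in number, so the union of their interiors is dense. On each interior we have an identity
$$
H(z)=\psi_\nu\big(z,\sigma(t,z),j^\kappa_{\sigma(t,z)}H\big),
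$$
valid for $(z,t)$ in an open set. Differentiating in $z$ with $t$ fixed expresses $j^i_zH$ as a universal definable function of $(z,w,j^{\kappa+i}_wH)$. Let $\Psi_i$ be the union over $\nu$ of the graphs of these functions.
\end{proof}

\subsection{Proof of Theorem $\ref{Main}$}
We first prove (b). Let $f$ be inflexible. Let $\cW$ be the open set of $(w_0,\bt)$ for which the chain \eqref{chain} satisfies $(w_j,w_{j-1})\in\cU$ for $j=1,\ldots,s$. It is a neighborhood of $(p,x(p),\ldots,x(p))$. Each mapping $(w_0,\bt)\mapsto(w_j,w_{j-1})$ is open. So by Proposition \ref{reflect} and Lemma \ref{prolong}, on a dense open subset $\cW'\subset\cW$ we have
$$
j^{(s-j)\kappa}_{w_j}H\in\Psi_{(s-j)\kappa}\big(w_j,w_{j-1},j^{(s-j+1)\kappa}_{w_{j-1}}H\big),\qquad j=1,\ldots,s.
$$
Composing these relations gives a universal finite correspondence $\Xi$ such that
\begin{equation}\label{Xi}
f(v(w_0,\bt))\in\Xi\big(w_0,\bt,j^{s\kappa}_{w_0}H\big),\qquad (w_0,\bt)\in\cW'.
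\end{equation}

Choose $\bt^0$ as in Lemma \ref{Segre}, with $(p,\bt^0)\in\cW$. Choose a real linear subspace $L\subset\bC^{ns}$ such that $v(p,\cdot)$, restricted to $\bt^0+L$, is a local diffeomorphism at $\bt^0$. By the inverse function theorem, there are a ball $L_0\subset L$ about $0$ and a ball $U_1$ about $p$ with the following property. For all $(w_0,\bt^1)$ close to $(p,\bt^0)$, the set $\{w_0\}\times(\bt^1+L_0)$ lies in $\cW$, and $v$ maps it diffeomorphically onto an open set containing $U_1$. By Baire's theorem, we can choose $(w_0,\bt^1)$ so that $(w_0,\bt^1+\theta)\in\cW'$ for all $\theta$ in a countable dense subset of $L_0$.

For an arbitrary parameter $\alpha=(w_0,\bt^1,L,J)$, define
$$
\Gamma(\alpha,z):=\bigcup_{\bt}\Xi(w_0,\bt,J),
$$
where $\bt$ runs over the isolated points of $\{\bt\in\bt^1+L\colon v(w_0,\bt)=z\}$. This is a universal finite correspondence. With the choices above and $J=j^{s\kappa}_{w_0}H$, relation \eqref{Xi} shows that $f(z)\in\Gamma(\alpha,z)$ for a dense set of $z\in U_1$. Part (b) now follows from Lemma \ref{branch}.

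To prove (a), apply Theorem \ref{Miller} to
$$
\varphi(\lambda,\lambda',p,r):=\sup\{|\zeta-\zeta'|\colon (z,\zeta)\in\cF_\lambda,\ (z,\zeta')\in\cF_{\lambda'},\ |z-p|=r\},
$$
and let $k$ be the resulting integer. Suppose that $\cF_\lambda$ and $\cF_{\lambda'}$ represent germs at $p$ with the same $k$-jet. Then $\varphi=O(r^{k+1})$, so $\varphi=0$ for all small $r$, and the germs are equal. \qed

\subsection{Proof of Corollary $\ref{cor}$}
Let $F$ be a holomorphic deformation of $f$ at a point $p'$ near $p$. Write
$$
F(z,\epsilon)=f(z)+\epsilon^j\xi(z)+O(\epsilon^{j+1}),\qquad\xi\not\equiv0.
$$
The points $z\in M$ with $\xi(z)\ne0$ are dense near $p'$.

(i) At such points $F(z,\cdot)$ is a nonconstant curve in $\hat M$, so $f(z)\in\cE$. The set $\cE$ is closed in $\hat M$ \cite{ARS13}. Hence a flexible germ sends a neighborhood of $p$ in $M$ into $\cE$.

(ii) Let $\hat\rho$ be a defining function. Complexification gives
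$$
\hat\rho\big(F(z,\epsilon),\ov{F(w,\epsilon')}\big)=0,\qquad w\in Q_z.
$$
Take $z\in M$. The coefficient of $\epsilon^j$, and its derivatives along $Q_z$ at $w=z$, show that $\xi(z)$ is complex tangent to $\hat M$ and Levi orthogonal to $f_*T^{1,0}_zM$. The coefficient of $\epsilon^j\bar\epsilon'^{\,j}$ at $w=z$ shows that $\xi(z)$ is a null vector of the Levi form. Since $f$ is transversal and the signatures are equal, the Levi form is definite on the orthogonal complement of $f_*T^{1,0}_zM$. Thus $\xi=0$ on $M$, a contradiction.

(iii) Near a point of $M$ where $f$ is biholomorphic, $\xi\circ f^{-1}$ is a nonzero holomorphic vector field tangent to $\hat M$. This contradicts holomorphic nondegeneracy.

Finally, a compact real-analytic subset of complex Euclidean space contains no complex curve \cite{DF78}. Hence $\partial\Omega$ is minimal and $\cE=\emptyset$ for $\hat M=\partial\hat\Omega$. The last assertion follows from (i), with $K=\partial\Omega$ and $\hat K=\partial\hat\Omega$, and from the identity theorem. \qed

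\section{The space of mappings}

In this section, we shall prove Theorem \ref{Param}. By Corollary \ref{cor}(i), all germs are inflexible.

\subsection{Parametrization by jets}
Consider the condition that a fiber $\cF_\lambda$ be, over some ball about $p$, the graph of a holomorphic mapping sending $M$ into $\hat M$ and $p$ into $\hat K$. This condition is definable. Hence $\cJ$ is definable. From now on $\lambda$ denotes a point of $\cJ$. By taking a definable section, we obtain a definable function $r>0$ on $\cJ$ and a definable mapping
$$
\Phi(\lambda,z),\qquad\lambda\in\cJ,\quad|z-p|<r(\lambda),
$$
such that $f_\lambda:=\Phi(\lambda,\cdot)$ is a holomorphic representative of the unique germ with $k$-jet $\lambda$.

Let $S\subset\cJ$ be definable, of dimension $e$. By cell decomposition, after removing a definable set of smaller dimension, we may assume the following. The set $S$ is a finite union of $e$-dimensional cells, on each of which $r$ is continuous. Moreover, for every $\lambda_0$ in such a cell there is a point $z_0$ such that $\Phi$, restricted to that cell, is real-analytic near $(\lambda_0,z_0)$.

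Complexify $\lambda$ in local coordinates on the cell. Then $\Phi$ is holomorphic in $(\lambda,z)$ near $(\lambda_0,z_0)$. For real $\lambda$ near $\lambda_0$, it is holomorphic in $z$ on a fixed ball containing $z_0$ and $p$. By the cross theorem of Bernstein and Siciak (see \cite{JP11}), a function with these two properties extends holomorphically to a neighborhood of $(\lambda_0,z)$ for every $z$ in that ball. In particular, $\Phi$ is real-analytic near $(\lambda_0,p)$. Starting from $S=\cJ$ and repeating the argument on the removed set, we obtain the required decomposition by induction on $e$.

\subsection{Strictly pseudoconvex targets}
Assume that $\hat M$ is a strictly pseudoconvex hypersurface, and let $\hat\rho$ be a defining function. We claim that Proposition \ref{reflect} holds with $l=1$ and $\kappa=N+2=\dim\cP_1$.

Let $z\in M\cap U$ with $\delta(z)\ne0$, and put $q=f(z)$. By \eqref{basic}, the space $V(z)$ consists of linear forms, and it contains $\partial\hat\rho(q)$. Suppose that $\xi\in\bC^{N+1}$ is annihilated by the differentials at $q$ of all the functions $g(\cdot,z,\bar t)$. The first component of $g$ shows that every form in $V(z)$ vanishes on $\xi$. In particular, $\xi$ is complex tangent to $\hat M$. The second component, at $t=x(z)$, then shows that the form
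$$
\eta\mapsto\sum_{i,j}\hat\rho_{\zeta_i\bar\zeta_j}(q,\bar q)\,\eta_i\bar\xi_j
$$
belongs to $V(z)$. Evaluating it at $\eta=\xi$, we see that the Levi form vanishes on $\xi$. Hence $\xi=0$.

Thus these differentials span the cotangent space at $f(z)$, first for this $z$ and then for all $z$ outside a proper analytic subset of $U$. By Lemma \ref{span}(ii) with $m=1$, the differentials of the functions in \eqref{Z} span it for $(z,w)$ outside a proper analytic subset of $\cU$. So $f(z)$ is isolated in $Z(z,w)$, and the last paragraph of the proof of Proposition \ref{reflect} proves the claim. Consequently \eqref{Xi} holds with jets in a vector space $\mathbf J$ whose dimension depends only on $n$, $c$, and $N$.

Let $S$ be one of the submanifolds found above. For $\lambda$ in a small definable open subset $S_0\subset S$, the same balls $\hat D,U_0,B_0,U,B$ serve for all $f_\lambda$. The enlarged mappings $H_\lambda(z)$ are definable in $(\lambda,z)$. Let $\cW_0\subset\cW$ be a ball about $(p,\bt^0)$ on which $v$ is a submersion in $\bt$. Consider the set of $(\lambda,w_0,\bt)\in S_0\times\cW_0$ such that $H_\lambda$ is holomorphic near $w_0$ and \eqref{Xi} holds for $f_\lambda$. This set is definable and dense, so it has interior points. Hence there are a point $w_0$ and nonempty definable open sets $S_1\subset S_0$ and $T\subset\bC^{ns}$ such that
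$$
f_\lambda(v(w_0,\bt))\in\Xi\big(w_0,\bt,j^{s\kappa}_{w_0}H_\lambda\big),\qquad\lambda\in S_1,\ \bt\in T.
$$

The definable mapping $\lambda\mapsto j^{s\kappa}_{w_0}H_\lambda$ from $S_1$ to $\mathbf J$ has finite fibers. Indeed, an infinite fiber would contain a nonconstant continuous arc. For each $z$ in the open set $v(w_0,T)$, the value $f_\lambda(z)$ would vary continuously along the arc within a finite set, and so would be constant. Then $f_\lambda$, and with it $\lambda=j^k_pf_\lambda$, would be constant along the arc, which is absurd. We conclude that $\dim S\le\dim_{\bR}\mathbf J$. This completes the proof of Theorem \ref{Param}. \qed

\end{document}
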